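\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spt}{spt}

\subjclass[2020]{Primary 49Q05, 49Q20; Secondary 53A10, 49K40.}
\keywords{Area-minimizing cones, quantitative stability, Plateau problem, Bochner inequality.}

\begin{document}

\title[Quantitative minimality of singular hypersurfaces]{A sharp quantitative form of minimality for singular area-minimizing hypersurfaces}
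\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every area-minimizing boundary in $\R^n$, whatever its singular set, satisfies a quadratic stability inequality. The perimeter deficit of a compactly supported competitor controls the square of the volume between the two boundaries, and even the square of its Riesz potential. In particular, the inequality proved by De Philippis and Maggi for Lawson cones holds for all area-minimizing hypercones, with a constant independent of the cone and of the dimension. As in the work of Cinti, Merlino and Ruffini, we perturb the perimeter by a small potential energy. The minimizers of the perturbed problem are then estimated by a Bochner inequality, in place of regularity theory. We also deduce a stability estimate on Riemannian manifolds.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background: quantitative inequalities for balls and for minimal hypersurfaces}

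Fusco, Maggi and Pratelli \cite{FMP} proved that the isoperimetric deficit of a set controls the square of its $L^1$ distance from balls. Cicalese and Leonardi \cite{CL} gave a second proof, in which a penalized problem and the regularity theory for the perimeter reduce the estimate to smooth perturbations of the sphere. A proof by calibrations has been given by Hensel and Laux \cite{HeL}. Fusco and Julin \cite{FJ} strengthened the inequality by means of an index which can be written in terms of a Riesz potential. Recently, Cinti, Merlino and Ruffini \cite{CMR} obtained this strong form for the fractional perimeter $P_s$. Their idea, which builds on \cite{DNRV}, is to read the estimate as the minimality of the ball, under a volume constraint and for small $\eps$, for the energy
\begin{equation}\label{eq:CMR}
P_s(F)+\eps V_s(F),\qquad V_s(F):=\sup_{y\in\R^n}\int_F\frac{dx}{|x-y|^s}.
\end{equation}

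The same stability question can be asked for the Plateau problem. A set $E$ of locally finite perimeter in an open set $\Omega$ is a \emph{perimeter minimizer in $\Omega$} if the \emph{deficit}
\begin{equation}\label{eq:deficit}
\delta(F):=P(F;A)-P(E;A)
\end{equation}
is nonnegative whenever $A$ is open and $F\Delta E\Subset A\Subset\Omega$. The deficit does not depend on $A$. One would like to bound it from below by $|F\Delta E|^2$.

For smooth hypersurfaces this problem is well understood. De Philippis and Maggi \cite{DM} showed that a smooth, uniquely area-minimizing hypersurface with boundary satisfies a quadratic stability inequality if and only if its second variation is positive. Related results for smooth critical points are in \cite{Wh,AFM,IM,CES}. These arguments write the relevant competitors as normal graphs over the given hypersurface.

For $n\ge8$ a minimizer may be singular \cite{BDG}, and then nearby minimizers need not be graphs over it. The singular case was left open in \cite{DM}, except for one explicit family. Developing the sub-calibrations of \cite{DP}, De Philippis and Maggi proved that
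\begin{equation}\label{eq:DM}
\left(\frac{|F\Delta E|}{R^n}\right)^2\le C\,\frac{P(F;B_R)-P(E;B_R)}{R^{n-1}},\qquad F\Delta E\Subset B_R,
\end{equation}
when $E$ is an area-minimizing Lawson cone, with six exceptions. (They use products of balls in place of $B_R$.) The six remaining cones were treated by Liu \cite{Liu}. For a cone with an isolated singularity, the foliation of Hardt and Simon \cite{HS} is a natural substitute for explicit sub-calibrations. We understand that a recent preprint of G.~Niu proves \eqref{eq:DM} for such cones, with a constant depending on the cone. We have not been able to consult it, and we claim no priority for that case.

The problem we address is whether \eqref{eq:DM} holds for \emph{every} area-minimizing hypercone and, more generally, for every perimeter minimizer. We know of no earlier result for general singular sets.

\subsection{Main results}

We answer this question in the affirmative.

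\begin{Theorem}\label{thm:main}
There is a universal constant $c_0>0$ with the following property. Let $n\ge2$, $R>0$, $R':=(1+\frac1n)R$, and let $E\subset\R^n$ be a perimeter minimizer in $B_{R'}$. Then
\begin{equation}\label{eq:main}
\delta(F)\ge c_0\min\left\{\frac{|F\Delta E|^2}{R^2P(E;B_{R'})},\ \frac{n|F\Delta E|}{R}\right\}\qquad\text{whenever }F\Delta E\subset B_R.
\end{equation}
\end{Theorem}

The first entry is read as $+\infty$ if $P(E;B_{R'})=0$. Since $P(E;B_{R'})\le e\,n\omega_nR^{n-1}$ and $|F\Delta E|\le\omega_nR^n$, inequality \eqref{eq:DM} follows for all minimizers, with $C=e\,n\omega_n/c_0$. For cones the dimension disappears altogether.

\begin{Corollary}\label{cor:cones}
Let $E\subset\R^n$ be a cone with vertex $0\in\partial E$ which minimizes the perimeter in $\R^n$. If $F\Delta E\Subset B_R$, then
\[
\frac{P(F;B_R)-P(E;B_R)}{P(E;B_R)}\ge\frac{c_0}{e}\left(\frac{|F\Delta E|}{R\,P(E;B_R)}\right)^2.
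\]
\end{Corollary}

No assumption is made on the singular set, and the cone need not be strictly stable or strictly minimizing. We also prove a strong form, where the volume is replaced by the potential energy in \eqref{eq:CMR}. The case $\alpha=0$ extends \eqref{eq:DM} to arbitrary domains.

\begin{Theorem}\label{thm:strong}
Let $\Omega\subset\R^n$ be open, let $K\subset\Omega$ be compact and let $0\le\alpha<\min\{2,n-1\}$. There is $C=C(n,\alpha,K,\Omega)$ such that, for every perimeter minimizer $E$ in $\Omega$,
\begin{equation}\label{eq:strong}
V_\alpha(F\Delta E)^2\le C\,\delta(F)\qquad\text{whenever }F\Delta E\subset K.
\end{equation}
\end{Theorem}

The exponent $2$ is optimal, and so is the range of $\alpha$ for $n\le3$.

Let us describe the proof. From \cite{CMR} we take the idea of turning the inequality into a statement on the minimum of the perimeter perturbed by a small, possibly singular, potential. Here the perturbed problem is
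\begin{equation}\label{eq:intro-pen}
\min_{F\supset E}\left\{\delta(F)-\eps\int_{F\setminus E}g\,dx\right\},
\end{equation}
and we want to show that its value is at least $-C\eps^2$. On $K$ the weight $g$ is a regularization of $|x-y|^{-\alpha}$. Away from $K$ we take it negative. If $E\cup G$ is a minimizer, it is enough to show that $\int_Gg\le C\eps$.

In \cite{CMR} the minimizers are shown to be smooth graphs, and a Fuglede-type expansion concludes the proof. This step is not available to us, but a formal linearization suggests a replacement. If $G$ were the region below a normal graph $\varphi\ge0$ over a smooth $\Sigma=\partial E$, with second fundamental form $A_\S$, then $-\Delta_\Sigma\varphi-|A_\Sigma|^2\varphi\approx\eps g$ on $\{\varphi>0\}$. Testing with a compactly supported $\psi\ge0$ and discarding the curvature term would give $\int_\Sigma\varphi\,\Delta_\Sigma\psi\le C\eps$. We prove a nonlinear form of this inequality (Proposition \ref{prop:key}), which reads
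\begin{equation}\label{eq:intro-key}
\int_G\m[\psi]\,dx\le C\eps,\qquad \m[\psi]:=\min_{|z|\le1}\big\{\Delta\psi-D^2\psi(z,z)\big\}.
\end{equation}
It involves neither the normal nor the curvature of $\partial E$. It then remains to choose $\psi$ and $g$ with $g\le\m[\psi]$.

To obtain \eqref{eq:intro-key}, we realize $E$ and $E\cup G$ as superlevel sets of one function, approximate this function by solutions of a capillarity equation, and integrate a Bochner identity between the two levels. Several ingredients are classical. The function solves a problem of Rudin--Osher--Fatemi type \cite{ROF}, whose link with prescribed curvature problems is known from \cite{BGT,Ch}. The approximation is an elliptic regularization as in \cite{ES}. Conditions on the traces of the Hessian over hyperplanes are studied in \cite{HL}. The superharmonicity of positive Jacobi fields is a basic tool in \cite{HS,Si}. The new point is inequality \eqref{eq:intro-key} for the region $G$ itself.

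As an application, we consider minimizers in a Riemannian manifold. There a closed minimal hypersurface may well be degenerate. We show that any degeneracy can be detected on an arbitrarily small piece of the regular part.

\begin{Theorem}\label{thm:riem}
Let $M$ be a closed Riemannian manifold of dimension $n\ge2$, let $\Omega\subset M$ be open and connected, and let $K\subset\Omega$ be compact. Let $E$ be a perimeter minimizer in $\Omega$, and let $B\subset\Omega$ be a nonempty open set which meets every connected component of $\partial^*E\cap\Omega$. Then there is $C>0$ such that
\begin{equation}\label{eq:riem}
|F\Delta E|^2\le C\Big(\delta(F)+|(F\Delta E)\cap B|^2\Big)\qquad\text{whenever }F\Delta E\subset K.
\end{equation}
In particular, if $K\ne\Omega$ and $K$ contains no component of $\partial^*E\cap\Omega$, then $|F\Delta E|^2\le C\delta(F)$ for all such $F$.
\end{Theorem}

All our estimates concern competitors which differ from $E$ on a compact subset of the region where $E$ is minimizing. For cones this is no restriction. Without it the estimates are false in general, and a nondegeneracy condition is needed. We do not extend to singular hypersurfaces the characterization of this condition by the second variation given in \cite{DM}.

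Section \ref{sec:prel} collects some preliminary facts. In Section \ref{sec:ex} we construct a minimizer of \eqref{eq:intro-pen}, and in Section \ref{sec:bochner} we prove \eqref{eq:intro-key} for it. The Euclidean results are deduced in Section \ref{sec:proofs}. Section \ref{sec:riem} contains the proof of Theorem \ref{thm:riem} and the counterexamples.

\section{Preliminary notions and results}\label{sec:prel}

Throughout, $M$ is a closed Riemannian manifold of dimension $n\ge2$ with $\Ric\ge-\kappa$, where $\kappa\ge0$. The Euclidean statements only involve a bounded region, which we regard as a subset of a large flat torus, with $\kappa=0$. Integrals with no measure indicated are taken with respect to the volume. Inclusions between sets of finite perimeter are understood up to null sets, and competitors have locally finite perimeter. We write $\partial E$ for the support of $D\chi_E$ and $\partial^*E$ for the reduced boundary.

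We recall some standard facts, for which we refer to \cite{Gi,Ma} and, in the Riemannian case, to \cite[Section 37]{SiGMT}.

\begin{Proposition}\label{prop:facts}
Let $E$ be a perimeter minimizer in $\Omega$.
\begin{itemize}
\item[(i)] The complement of $E$ is also a minimizer, and $\delta(F\cup E)+\delta(F\cap E)\le\delta(F)$ whenever $F\Delta E\Subset\Omega$.
\item[(ii)] In $\R^n$, if $B_r(x)\subset\Omega$ then $P(E;B_r(x))\le n\omega_nr^{n-1}$. If moreover $x\in\partial E$, then $P(E;B_r(x))\ge\omega_{n-1}r^{n-1}$.
\item[(iii)] The set $\partial^*E\cap\Omega$ is a smooth minimal hypersurface, relatively open in $\partial E$. The singular set $(\partial E\setminus\partial^*E)\cap\Omega$ is empty if $n\le7$, and has Hausdorff dimension at most $n-8$ otherwise. If $E$ contains a smooth ball whose boundary passes through $x\in\partial E\cap\Omega$, then $x\in\partial^*E$.
\end{itemize}
\end{Proposition}

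Point (iii) will be used only in Section \ref{sec:riem}.

We turn to the operator $\m$ defined in \eqref{eq:intro-key}. If $\lambda_1\le\dots\le\lambda_n$ are the eigenvalues of $D^2\psi$, then
\begin{equation}\label{eq:m}
\m[\psi]=\Delta\psi-\max\{\lambda_n,0\}\ge\sum_{i=1}^n\min\{\lambda_i,0\}.
\end{equation}
Being a minimum of linear operators, $\m$ is positively homogeneous and superadditive.

\begin{Lemma}\label{lem:kernel}
Let $b\le2$, $b\ne0$, and $0<r\le1$.
\begin{itemize}
\item[(i)] In $\R^n$, let $q:=|x-y|^2+r^2$. Then, as a function of $x$,
\[
\m\big[q^{b/2}/b\big]\ge(n-3+b)\,q^{b/2-1}.
\]
\item[(ii)] On $M$, let $q:=d(x,y)^2+r^2$ and assume $n-3+b>0$. There are a cut-off function $0\le\zeta\le1$ and constants $c,C>0$, independent of $r$ and $y$, such that $k_{b,r}(x,y):=\zeta(d(x,y))\,q^{b/2}/b$ is smooth and
\[
\m[k_{b,r}(\cdot,y)]\ge c\,q^{b/2-1}-C\qquad\text{on }M.
\]
\end{itemize}
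\end{Lemma}

\begin{proof}
In $\R^n$ we have
\[
D^2\big(q^{b/2}/b\big)=q^{b/2-1}\Big(I+(b-2)\frac{(x-y)\otimes(x-y)}{q}\Big).
\]
The matrix in brackets has the eigenvalue $1$ with multiplicity $n-1$, and a further eigenvalue in $[b-1,1]$. Thus (i) follows from \eqref{eq:m}. On $M$ we have $D^2(d^2/2)=I+O(d^2)$ near the diagonal, so the same computation gives the lower bound $(n-3+b-Cd^2)q^{b/2-1}$. Choose $r_0$ below the injectivity radius with $2Cr_0^2\le n-3+b$, and take $\zeta=1$ on $[0,r_0/2]$ and $\zeta=0$ on $[r_0,\infty)$. Where $d\ge r_0/2$, all the terms are bounded.
\end{proof}

\section{Existence of minimizers}\label{sec:ex}

In this section and in the next one we fix a perimeter minimizer $E$ in $\Omega\subset M$, a compact set $D\subset\Omega$, a number $\eps>0$, and two functions
\[
\rho,\gamma\in C^\infty(M),\qquad\rho>0,\qquad\gamma\le1.
\]
We study problem \eqref{eq:intro-pen} with $g=\rho\gamma$, that is,
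\begin{equation}\label{eq:pen}
\min\left\{\delta(F)-\eps\int_{F\setminus E}\rho\gamma\ :\ E\subset F\subset E\cup D\right\}.
\end{equation}
The problem only involves $E$ near $D$. After intersecting $E$ with a smooth open set $A$ such that $D\subset A\Subset\Omega$, we may assume in these two sections that $E$ has finite perimeter in $M$. Then $\delta(F)=P(F)-P(E)\ge0$ whenever $F\Delta E\subset D$.

We shall find a minimizer as a superlevel set. Define
\[
u:=\begin{cases}2&\text{in }E,\\ \gamma&\text{in }D\setminus E,\\ -1&\text{elsewhere,}\end{cases}
\qquad\qquad
\J(w):=|Dw|(M)+\frac\eps2\int_D\rho\,(w-u)^2.
\]
We call $w\in BV(M)\cap L^2(M)$ \emph{admissible} if $w=u$ a.e.\ outside $D$. For instance, $3\chi_E-1$ is admissible. By the direct method and strict convexity, $\J$ has a unique admissible minimizer, which we denote by $v$. It is bounded, since truncating at the levels $\inf u$ and $\sup u$ does not increase $\J$.

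The next lemma is a version of a known fact \cite{Ch}. We include the proof because of the weight and of the exterior condition.

\begin{Lemma}\label{lem:levels}
For every $\tau\in(-1,2)$, the set $\{v>\tau\}$ minimizes
\[
\E_\tau(F):=P(F)+\eps\int_{F\cap D}\rho\,(\tau-u)
\]
among all sets $F$ with $F\Delta E\subset D$.
\end{Lemma}

\begin{proof}
Set $\ell:=\eps\rho(v-u)\chi_D$. If $w$ is admissible, we compare $v$ with $v+t(w-v)$, use the convexity of the total variation and let $t\to0^+$. This gives
\begin{equation}\label{eq:linearized}
|Dv|(M)+\int_M\ell v\le|Dw|(M)+\int_M\ell w.
\end{equation}
Let $F\Delta E\subset D$. For $0<t<2-\tau$ set $v_t:=\min\{(v-\tau)^+,t\}$. Outside $D$ we have $v_t=t\chi_E=t\chi_F$, so $w:=v-v_t+t\chi_F$ is admissible. By the coarea formula, $|Dv|(M)=|D(v-v_t)|(M)+|Dv_t|(M)$. Hence \eqref{eq:linearized} yields
\[
|Dv_t|(M)+\int_M\ell v_t\le t\Big(P(F)+\int_F\ell\Big).
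\]
We divide by $t$ and let $t\to0^+$. By lower semicontinuity, $\{v>\tau\}$ minimizes $P(F)+\int_F\ell$. Finally,
\[
\E_\tau(F)=P(F)+\int_F\ell-\eps\int_{F\cap D}\rho\,(v-\tau),
\]
and the last integral is largest when $F=\{v>\tau\}$.
\end{proof}

\begin{Proposition}\label{prop:exist}
We have $v\ge2$ a.e.\ in $E$ and $v\le1$ a.e.\ outside $E$. The set
\begin{equation}\label{eq:G}
G:=\{0<v<2\}=\{0<v\le1\}
\end{equation}
is contained in $D\setminus E$, and $E\cup G$ is a minimizer of \eqref{eq:pen}.
\end{Proposition}

\begin{proof}
If $1<\tau<2$, then $\tau-u$ is negative in $E$ and positive outside $E$. Therefore, for $F\Delta E\subset D$,
\[
\E_\tau(F)-\E_\tau(E)=\delta(F)+\eps\int_{F\Delta E}\rho\,|\tau-u|.
\]
Thus $E$ is the only minimizer of $\E_\tau$, and Lemma \ref{lem:levels} gives $\{v>\tau\}=E$. This proves the first claim. Since $v=-1$ outside $D\cup E$, we also get $G\subset D\setminus E$. Finally, $E\cup G=\{v>0\}$ minimizes $\E_0$. On sets containing $E$, this functional differs from the one in \eqref{eq:pen} by a constant.
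\end{proof}

\section{A Bochner inequality for minimizers}\label{sec:bochner}

We now prove the main estimate for the set $G$. For a smooth function $\psi\ge0$ we write
\begin{equation}\label{eq:R}
\mathcal R[\psi]:=(2-\gamma)\big(\rho|\nabla\psi|+\psi|\nabla\rho|\big)+\rho\psi|\nabla\gamma|.
\end{equation}

\begin{Proposition}\label{prop:key}
Let $G$ be the set in \eqref{eq:G}. For every nonnegative $\psi\in C^\infty(M)$ vanishing outside $D$,
\begin{equation}\label{eq:key}
\int_G\big(\m[\psi]-\kappa\psi\big)\le\eps\int_G\mathcal R[\psi]+\eps\int_{\partial^*E}(2-\gamma)\rho\psi\,d\Ha^{n-1}.
\end{equation}
\end{Proposition}

We begin with a computation for smooth functions. Given $w\in C^\infty(M)$ and $0<\sigma\le1$, set
\begin{equation}\label{eq:WZ}
W:=\sqrt{\sigma^2+|\nabla w|^2},\qquad Z:=\frac{\nabla w}{W},\qquad T:=I-Z\otimes Z,\qquad h:=\dive Z,\qquad Y:=\nabla_ZZ.
\end{equation}
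Note that $|Z|<1$, so that $T$ is positive definite.

\begin{Lemma}\label{lem:bochner}
We have
\begin{equation}\label{eq:bochner}
Y=\frac{T\nabla W}{W},\qquad\dive Y\ge\langle Z,\nabla h\rangle-\kappa|Z|^2.
\end{equation}
Moreover, for all nonnegative $\psi\in C^\infty(M)$ and $\beta\in C_c^\infty(\R)$,
\begin{equation}\label{eq:integrated}
\begin{split}
\int_M\beta(w)\big(\m[\psi]-\kappa\psi\big)\le{}&\int_M\beta(w)\big(|h||\nabla\psi|-\psi\langle Z,\nabla h\rangle\big)\\
&+\sigma\|\beta\|_{C^2}\int_M\big(2|\nabla\psi|+|h|\psi+\psi\big).
\end{split}
\end{equation}
\end{Lemma}

\begin{proof}
Differentiating, we find $\nabla W=D^2w\,Z$ and $\nabla Z=W^{-1}T\,D^2w$. This gives the formula for $Y$, and also
\[
\tr\big((\nabla Z)^2\big)=W^{-2}\big|T^{1/2}D^2w\,T^{1/2}\big|^2\ge0.
\]
The inequality in \eqref{eq:bochner} now follows from the identity
\[
\dive(\nabla_ZZ)=\tr\big((\nabla Z)^2\big)+\langle Z,\nabla\dive Z\rangle+\Ric(Z,Z),
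\]
which holds for every vector field.

To prove \eqref{eq:integrated}, we consider the field
\[
X:=T\nabla\psi+\psi Y.
\]
We have
\[
\dive(T\nabla\psi)=\Delta\psi-D^2\psi(Z,Z)-h\langle Z,\nabla\psi\rangle-\langle Y,\nabla\psi\rangle.
\]
The last term cancels with the corresponding term in $\dive(\psi Y)$. Hence, by \eqref{eq:bochner},
\begin{equation}\label{eq:divX}
\dive X\ge\m[\psi]-\kappa\psi-|h||\nabla\psi|+\psi\langle Z,\nabla h\rangle.
\end{equation}

Next we show that the flux of $X$ through the level sets of $w$ is small on average. Let $\theta:=\sigma^2/W$, so that $0<\theta\le\sigma$. Then
\[
T\nabla w=(1-|Z|^2)\nabla w=\theta Z,\qquad
\langle Y,\nabla w\rangle=\frac{\theta}{W}\langle Z,\nabla W\rangle=-\langle Z,\nabla\theta\rangle.
\]
Integrating by parts twice, we obtain
\[
\begin{split}
\int_M\beta(w)\dive X&=-\int_M\beta'(w)\big(\theta\langle Z,\nabla\psi\rangle-\psi\langle Z,\nabla\theta\rangle\big)\\
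&=-\int_M\theta\Big(2\beta'(w)\langle Z,\nabla\psi\rangle+\beta'(w)\psi h+\beta''(w)\psi\langle Z,\nabla w\rangle\Big).
\end{split}
\]
Since $\theta\langle Z,\nabla w\rangle=\sigma^2|Z|^2\le\sigma$, the right-hand side is bounded by the last term in \eqref{eq:integrated}. We conclude by \eqref{eq:divX}.
\end{proof}

The functions to which we apply this lemma solve a capillarity equation.

\begin{Lemma}\label{lem:smooth}
Let $0<\sigma\le1$ and $a,f\in C^\infty(M)$, with $a>0$. There is $w\in C^\infty(M)$ such that, in the notation \eqref{eq:WZ},
\begin{equation}\label{eq:capillary}
\dive Z=a(w-f),\qquad\min f\le w\le\max f.
\end{equation}
For every bounded $\tilde w\in BV(M)$ it satisfies
\begin{equation}\label{eq:smoothmin}
\int_M|\nabla w|+\frac12\int_Ma(w-f)^2\le|D\tilde w|(M)+\frac12\int_Ma(\tilde w-f)^2+\sigma|M|.
\end{equation}
\end{Lemma}

\begin{proof}
We first establish a priori estimates for a smooth solution. The bounds on $w$ follow from the maximum principle. At a maximum point of $W$ we have $\dive Y=W^{-1}\tr(TD^2W)\le0$. At this point \eqref{eq:bochner} gives
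\[
0\ge\langle Z,\nabla h\rangle-\kappa|Z|^2\ge|Z|\Big(a|\nabla w|-|w-f||\nabla a|-a|\nabla f|-\kappa\Big).
\]
Thus $|\nabla w|$ is bounded in terms of the data, and the equation is uniformly elliptic along $w$. H\"older estimates for the gradient \cite[Theorem 13.1]{GT} and Schauder estimates then bound all the derivatives of $w$.

These bounds remain uniform if $f$ is replaced by $tf$, with $t\in[0,1]$. For $t=0$ we have the solution $w=0$. The linearized operator $\phi\mapsto\dive(W^{-1}T\nabla\phi)-a\phi$ is invertible, because $a>0$. The continuity method therefore gives a solution for $t=1$.

By convexity, $w$ minimizes $\int_M\sqrt{\sigma^2+|\nabla w|^2}+\frac12\int_Ma(w-f)^2$ among smooth functions. We get \eqref{eq:smoothmin} by approximating $\tilde w$ with smooth functions, strictly in $BV$ and in $L^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
We first approximate the function $v$ of Section \ref{sec:ex}. Let $\xi\ge0$ be a smooth function with $\{\xi=0\}=D$, and set $a_j:=\eps\rho+j\xi$. On $D$ we have $a_j=\eps\rho$ and $\nabla a_j=\eps\nabla\rho$.

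Choose smooth functions $0\le\chi_j\le1$ such that $\chi_j\to\chi_E$ in $L^1$ and $\int_M|\nabla\chi_j|\to P(E)$. The measures $|\nabla\chi_j|\,dx$ then converge weakly to the restriction of $\Ha^{n-1}$ to $\partial^*E$. Choose also smooth functions $0\le\zeta_j\le1$, equal to $1$ near $D$, with $\zeta_j\to\chi_D$ in $L^1$. Set
\[
f_j:=2\chi_j+(1-\chi_j)\big(\zeta_j\gamma-(1-\zeta_j)\big).
\]
These functions are uniformly bounded and converge to $u$ in $L^2$. By taking the approximations fast enough, we may assume that $\int_Ma_j(f_j-u)^2\to0$. Moreover,
\begin{equation}\label{eq:gradf}
|\nabla f_j|\le|\nabla\gamma|+(2-\gamma)|\nabla\chi_j|\qquad\text{on }D.
\end{equation}

Let $v_j$ be given by Lemma \ref{lem:smooth} with $\sigma=1/j$, $a=a_j$ and $f=f_j$. The functions $v_j$ are uniformly bounded. Since $v=u$ outside $D$, inequality \eqref{eq:smoothmin} with $\tilde w=v$ gives
\[
\limsup_{j\to\infty}\left(\int_M|\nabla v_j|+\frac12\int_Ma_j(v_j-f_j)^2\right)\le\J(v).
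\]
Hence a subsequence converges in $L^2$ and a.e.\ to some $w\in BV(M)$. This limit satisfies $\int_M\xi(w-u)^2=0$, so it is admissible, and $\J(w)\le\J(v)$. By uniqueness, $w=v$.

Now let $Z_j$ and $h_j=a_j(v_j-f_j)$ be associated with $v_j$ as in \eqref{eq:WZ}. Since $\langle Z_j,\nabla v_j\rangle\ge0$, on $D$ we have
\[
|h_j|=\eps\rho|v_j-f_j|,\qquad-\langle Z_j,\nabla h_j\rangle\le\eps|v_j-f_j||\nabla\rho|+\eps\rho|\nabla f_j|.
\]
Fix $\beta\in C_c^\infty((0,2))$ with $0\le\beta\le1$. By \eqref{eq:integrated} and \eqref{eq:gradf},
\[
\begin{split}
\int_M\beta(v_j)\big(\m[\psi]-\kappa\psi\big)\le{}&\eps\int_M\beta(v_j)\Big(|v_j-f_j|\big(\rho|\nabla\psi|+\psi|\nabla\rho|\big)+\rho\psi|\nabla\gamma|\Big)\\
&+\eps\int_M(2-\gamma)\rho\psi|\nabla\chi_j|+\frac Cj,
\end{split}
\]
with $C$ independent of $j$. We let $j\to\infty$, and then we let $\beta$ increase to $\chi_{(0,2)}$, so that $\beta(v)\to\chi_G$. On $G$ we have $0<v\le1$ and $u=\gamma\le1$, hence $|v-u|\le2-\gamma$. This proves \eqref{eq:key}.
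\end{proof}

\section{The minimum of the perturbed problem and proof of Theorems \ref{thm:main} and \ref{thm:strong}}\label{sec:proofs}

Proposition \ref{prop:key} reduces the stability estimates to the choice of a test function.

\begin{Proposition}\label{prop:master}
Let $E,D,\eps,\rho,\gamma$ be as in Section \ref{sec:ex}, with $\kappa=0$. Let $\psi\ge0$ be a smooth function, vanishing outside $D$, such that
\begin{equation}\label{eq:cond}
\m[\psi]\ge\rho\gamma+\eps\,\mathcal R[\psi]\qquad\text{on }D.
\end{equation}
Then, whenever $F\Delta E\subset D$,
\begin{equation}\label{eq:master}
\delta(F)\ge\eps\int_{F\Delta E}\rho\gamma-2\eps^2\int_{\partial^*E}(2-\gamma)\rho\psi\,d\Ha^{n-1}.
\end{equation}
\end{Proposition}

\begin{proof}
Denote the last integral by $I$. By \eqref{eq:key} and \eqref{eq:cond}, we have $\int_G\rho\gamma\le\eps I$. Since $E\cup G$ minimizes \eqref{eq:pen} and $\delta(E\cup G)\ge0$, we get
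\[
\delta(F\cup E)-\eps\int_{F\setminus E}\rho\gamma\ge\delta(E\cup G)-\eps\int_G\rho\gamma\ge-\eps^2I.
\]
The same argument, applied to the complement of $E$, gives
\[
\delta(F\cap E)-\eps\int_{E\setminus F}\rho\gamma\ge-\eps^2I.
\]
We add the two inequalities and use Proposition \ref{prop:facts}(i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By scaling we assume $R=1$. All the constants in this proof are independent of $n$. Fix a smooth function $\eta:\R\to[0,1]$ with $\eta=1$ on $(-\infty,0]$ and $\eta=0$ on $[\frac14,\infty)$. We set
\[
t:=n(|x|-1),\qquad D:=\{t\le\tfrac34\},\qquad\rho:=1,\qquad\psi(x):=\frac{|x|^2}{n-1}\,\eta\big(t-\tfrac12\big).
\]
Write $\psi(x)=\Psi(|x|)$. Since $|x|\le2$ on $D$, we have $\Psi\le C/n$, $|\Psi'|\le C$ and $|\Psi''|\le Cn$. Where $t\le\frac12$ we have $\m[\psi]=2$. Where $t\ge\frac12$, by \eqref{eq:m},
\[
\m[\psi]\ge-|\Psi''|-(n-1)\frac{|\Psi'|}{|x|}\ge-C_1n
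\]
for some $C_1\ge1$. Define
\[
\gamma:=1-(2C_1n+1)\big(1-\eta(t)\big).
\]
Then $\gamma\le1$ everywhere, $\gamma=1$ on $B_1$, and $\gamma=-2C_1n$ where $t\ge\frac14$. It follows that $\m[\psi]\ge\gamma+1$ on $D$. Moreover $2-\gamma\le Cn$ and $|\nabla\gamma|\le Cn^2$, so that
\[
\mathcal R[\psi]\le C_2n,\qquad(2-\gamma)\psi\le C_2
\]
for some $C_2$. Thus \eqref{eq:cond} holds for $\eps\le1/(C_2n)$. Setting $V:=|F\Delta E|$ and $p:=P(E;B_{1+1/n})$, we deduce from \eqref{eq:master} that
\[
\delta(F)\ge\eps V-2C_2\eps^2p\qquad\text{for all }0<\eps\le\frac1{C_2n}.
\]

If $0<V\le4p/n$, we may take $\eps=V/(4C_2p)$, and we get $\delta(F)\ge V^2/(8C_2p)$. Suppose instead that $V>4p/n$. The divergence theorem, applied to the field $x$ on $F\Delta E\subset B_1$, gives
\[
nV\le P(F\Delta E)\le\delta(F)+2p.
\]
Hence $\delta(F)\ge nV/2$, and \eqref{eq:main} holds in both cases.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:cones}]
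Since $E$ is a cone,
\[
P(E;B_{R'})=\big(1+\tfrac1n\big)^{n-1}P(E;B_R)\le e\,P(E;B_R).
\]
Moreover, $|F\Delta E|\le\omega_nR^n\le2\omega_{n-1}R^n\le nR\,P(E;B_R)$ by Proposition \ref{prop:facts}(ii). Therefore both entries of the minimum in \eqref{eq:main} are at least $|F\Delta E|^2/(eR^2P(E;B_R))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
Here the constants depend only on $n,\alpha,K,\Omega$. Choose compact sets $K'$ and $D$ such that $K\subset\operatorname{int}K'$, $K'\subset\operatorname{int}D$ and $D\subset\Omega$. Choose smooth functions $\zeta,\eta$ with values in $[0,1]$, such that $\zeta=1$ on $K$, $\spt\zeta\subset K'$, $\eta=1$ near $K'$ and $\spt\eta\subset D$.

The projection onto the convex hull of $K$ does not increase distances from points of $K$. So, in the definition of $V_\alpha(F\Delta E)$, it suffices to consider $y$ in this convex hull. Fix such a point $y$ and $0<r\le1$. Near $D$ we set
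\[
q:=|x-y|^2+r^2,\qquad\rho:=q^{-\alpha/2},\qquad\psi:=\frac{2\,\eta\,q^{1-\alpha/2}}{(2-\alpha)(n-1-\alpha)}.
\]
We extend $\psi$ by zero, and $\rho$ as any smooth positive function. By Lemma \ref{lem:kernel}(i) with $b=2-\alpha$, we have $\m[\psi]\ge2\rho$ on $K'$. Since $r^2\le q\le C$ on $D$, we also have there
\[
\psi\le C,\qquad|\nabla\psi|\le\frac Cr,\qquad|\nabla\rho|\le\frac{C\rho}r,\qquad|D^2\psi|\le C\rho.
\]
In particular, $\m[\psi]\ge-C_1\rho$ on $D$ for some $C_1>0$. Let $\gamma:=1-(C_1+2)(1-\zeta)$. Then $\gamma=1$ on $K$, while on $D$
\[
\m[\psi]\ge\rho\gamma+\rho,\qquad\mathcal R[\psi]\le\frac{C_2\rho}{r}.
\]
Thus \eqref{eq:cond} holds with $\eps=r/C_2$.

By Proposition \ref{prop:facts}(ii) and a covering argument, $P(E;D\cap B_t(y))\le Ct^{n-1}$ for all $t>0$. As $\alpha<n-1$, it follows that $\int_{\partial^*E\cap D}\rho\,d\Ha^{n-1}\le C$. Hence \eqref{eq:master} gives
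\[
\int_{F\Delta E}\rho\le C\Big(\frac{\delta(F)}r+r\Big).
\]
Outside $B_r(y)$ we have $|x-y|^{-\alpha}\le2\rho$. The integral of $|x-y|^{-\alpha}$ over $B_r(y)$ is $Cr^{n-\alpha}\le Cr$. Taking the supremum over $y$, we conclude that
\[
V_\alpha(F\Delta E)\le C\Big(\frac{\delta(F)}r+r\Big)\qquad\text{for all }0<r\le1.
\]
If $0<\delta(F)\le1$ we choose $r=\delta(F)^{1/2}$, and if $\delta(F)=0$ we let $r\to0$. If $\delta(F)>1$, then \eqref{eq:strong} follows from $V_\alpha(F\Delta E)\le V_\alpha(K)<\infty$.
\end{proof}

\begin{Remark}[Dependence on a forcing term]
In the setting of Theorem \ref{thm:strong}, let $F$ minimize $\delta(F)-\int_{F\cap K}H$ among the sets with $F\Delta E\subset K$, where $|H(x)|\le\Lambda|x-y|^{-\alpha}$. Comparison with $E$ gives $\delta(F)\le\Lambda V_\alpha(F\Delta E)$, and then \eqref{eq:strong} yields $V_\alpha(F\Delta E)\le C\Lambda$. In particular $|F\Delta E|\le C\|H\|_{L^\infty}$, even though $\partial F$ need not be a graph over $\partial E$.
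\end{Remark}

\section{A quantitative inequality on Riemannian manifolds}\label{sec:riem}

On a manifold there may be no function $\psi$ satisfying the analogue of \eqref{eq:cond} on a large set, so we argue by compactness. As in \cite{CMR}, density estimates show that the minimizers of the perturbed problem stay close to $\partial E$. Proposition \ref{prop:key} then prevents their volume from concentrating on the singular set.

\begin{proof}[Proof of Theorem \ref{thm:riem}]
The last assertion follows from \eqref{eq:riem} with $B=\Omega\setminus K$. To prove \eqref{eq:riem}, let $K_0:=K\setminus B$, which we may assume nonempty, and let $D\subset\Omega$ be a compact neighborhood of $K$. Let $N_j$ be the $\frac1j$-neighborhood of $K_0$. Choose $\gamma_j\in C^\infty(M)$ with $-j\le\gamma_j\le1$, such that $\gamma_j=1$ on $K_0$ and $\gamma_j=-j$ outside $N_j$. Set
\[
L_j:=j\big(2+j+\max|\nabla\gamma_j|\big).
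\]

\emph{Step 1. A limit measure.} Suppose that \eqref{eq:riem} fails for every $C$. For any competitor $F$, one of the sets $F\setminus E$ and $E\setminus F$ carries at least half of the volume of $F\Delta E$. We use Proposition \ref{prop:facts}(i) and, if necessary, replace $E$ by its complement. Then, for infinitely many $j$, there are sets $E\subset F_j\subset E\cup K$ with $m_j:=|F_j\setminus E|>0$ and
\[
\delta(F_j)\le\frac{m_j^2}{4L_j},\qquad|(F_j\setminus E)\cap B|\le\frac{m_j}{4(j+1)}.
\]
In particular, $\int_{F_j\setminus E}\gamma_j\ge\frac34m_j$. Let $G_j$ be the set given by Proposition \ref{prop:exist} with $\rho=1$, $\gamma=\gamma_j$ and $\eps=\eps_j:=m_j/L_j$. Note that $\eps_j\to0$. Comparing $E\cup G_j$ with $F_j$, we find
\[
0\le\delta(E\cup G_j)\le\eps_j\Big(\int_{G_j}\gamma_j-\frac{m_j}2\Big).
\]
Consequently,
\begin{equation}\label{eq:Gj}
|G_j|\ge\frac{m_j}2,\qquad|G_j\setminus N_j|\le\frac{|G_j|}j,\qquad\delta(E\cup G_j)\to0.
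\end{equation}
Along a subsequence, the measures $|G_j|^{-1}\chi_{G_j}\,dx$ converge weakly to a probability measure $\mu$ supported in $K_0$. For a fixed $\psi$, the right-hand side of \eqref{eq:key} divided by $|G_j|$ is at most
\[
C\eps_j\frac{L_j}j\Big(1+\frac1{|G_j|}\Big)\le\frac{C(m_j+2)}j\longrightarrow0.
\]
We deduce that
\begin{equation}\label{eq:mu}
\int\big(\m[\psi]-\kappa\psi\big)\,d\mu\le0\qquad\text{for every nonnegative }\psi\in C^\infty(M).
\end{equation}
The restriction on the support of $\psi$ has been removed by multiplying $\psi$ by a cut-off function equal to $1$ near $K$. We will show that $\mu=0$, which is a contradiction.

\emph{Step 2. The measure $\mu$ is supported in $\partial E$.} By \eqref{eq:Gj} and compactness, a further subsequence of $G_j$ converges in $L^1$ to a set $G_\infty\subset K_0\setminus E$ with $\delta(E\cup G_\infty)=0$. Thus $E':=E\cup G_\infty$ is also a perimeter minimizer in $\Omega$, and it agrees with $E$ in $B$.

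Let $\Sigma$ be a component of $\partial^*E\cap\Omega$. The set $\Sigma\cap\partial E'$ is closed in $\Sigma$ and contains $\Sigma\cap B\ne\emptyset$. It is also open in $\Sigma$. Indeed, at each of its points $E'$ contains a tangent ball, so $\partial E'$ is smooth there by Proposition \ref{prop:facts}(iii). By the strong maximum principle, $\partial E'$ coincides with $\Sigma$ near that point. Hence $\partial^*E\cap\Omega\subset\partial^*E'$, with the same normal. Since $\delta(E')=0$, we get $D\chi_{E'}=D\chi_E$ in $\Omega$. As $\Omega$ is connected and $E'=E$ in $B$, this means $E'=E$. Therefore $|G_j|\to0$.

Now let $x\in K_0\setminus\partial E$. A small ball $B_{2r}(x)\Subset\Omega$ is either contained in $E$ or disjoint from it. In the first case it does not meet $G_j$. In the second case, set $m(t):=|G_j\cap B_t(x)|$ and compare $E\cup G_j$ with $E\cup(G_j\setminus B_t(x))$. Using $\gamma_j\le1$ and the isoperimetric inequality for small sets, we obtain for a.e.\ $t<2r$
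\[
c\,m(t)^{\frac{n-1}n}\le P(G_j\cap B_t(x))\le2m'(t)+\eps_jm(t).
\]
For large $j$ the last term can be absorbed. By integration, $m(r)>0$ then implies $m(2r)\ge cr^n$, which is impossible for large $j$ because $|G_j|\to0$. In both cases $x\notin\spt\mu$.

\emph{Step 3. The measure $\mu$ does not charge the regular part.} Let $\Sigma$ be a component of $\partial^*E\cap\Omega$, with unit normal $\nu$, and let $\phi\in C_c^\infty(\Sigma)$ be nonnegative. Take a tubular neighborhood $U$ of a relatively compact open subset of $\Sigma$ containing $\spt\phi$, so thin that $U\cap\partial E\subset\Sigma$. Let $d_\Sigma$ be the signed distance from $\Sigma$ in $U$. Extend $\phi$ to a nonnegative $\tilde\phi\in C_c^\infty(U)$, and choose a nonnegative $\eta\in C_c^\infty(U)$ with $\eta=1$ near $\spt\tilde\phi$.

For $\psi_N:=\tilde\phi+N\eta\,d_\Sigma^2$ we have $D^2\psi_N=D^2\tilde\phi+2N\eta\,\nu\otimes\nu$ on $\Sigma\cap U$. By \eqref{eq:m} and the minimality of $\Sigma$, as $N\to\infty$,
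\[
\m[\psi_N]\to\Delta\tilde\phi-D^2\tilde\phi(\nu,\nu)=\Delta_\Sigma\phi\qquad\text{uniformly on }\Sigma\cap U.
\]
Thus \eqref{eq:mu} and Step 2 give
\begin{equation}\label{eq:super}
\int_\Sigma(\Delta_\Sigma\phi-\kappa\phi)\,d\mu\le0\qquad\text{for every nonnegative }\phi\in C_c^\infty(\Sigma).
\end{equation}
Suppose that $\mu$ vanishes on an intrinsic ball of $\Sigma$ with center $z$ and radius $r$, where $2r$ is smaller than the injectivity radius of $\Sigma$ at $z$. Let $s$ be the intrinsic distance from $z$, and let $\phi:=\exp(-\lambda/(4r^2-s^2))$ for $s<2r$, extended by zero. For $\lambda$ large we have $\Delta_\Sigma\phi-\kappa\phi>0$ where $r\le s<2r$. By \eqref{eq:super}, $\mu$ vanishes on the ball of radius $2r$. Since $\mu(\Sigma\cap B)=0$ and $\Sigma$ is connected, it follows that $\mu(\Sigma)=0$.

\emph{Step 4. The measure $\mu$ does not charge the singular set.} By Steps 2 and 3, $\mu$ is concentrated on the singular set $S$. This is already a contradiction if $n\le7$, so let $n\ge8$. We say that a measure $\lambda$ has finite $a$-energy if
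\[
\iint d(x,y)^{-a}\,d\lambda(x)\,d\lambda(y)<\infty.
\]
We first apply \eqref{eq:mu} to $\psi(x):=\int k_{1,r}(x,y)\,d\mu(y)$, which is nonnegative and bounded uniformly in $r$. By Lemma \ref{lem:kernel}(ii) and the superadditivity of $\m$, letting $r\to0$ we find that $\mu$ has finite $1$-energy.

Next, suppose that a nonzero measure $\lambda\le\mu$ has finite $a$-energy, with $0<a<n-3$. There is a compact set $S'$ with $\lambda(S')>0$ on which $\int d(\cdot,y)^{-a}\,d\lambda(y)$ is bounded by some constant $A$. Let $\lambda'$ be the restriction of $\lambda$ to $S'$. If $x\in M$ and $x'$ is a point of $S'$ nearest to $x$, then $d(x',y)\le2d(x,y)$ for all $y\in S'$. Hence $\int d(x,y)^{-a}\,d\lambda'(y)\le2^aA$ for every $x\in M$. The function
\[
\psi(x):=\frac{2^aA}{a}+\int k_{-a,r}(x,y)\,d\lambda'(y)
\]
therefore takes values in $[0,2^aA/a]$. Using \eqref{eq:mu} and Lemma \ref{lem:kernel}(ii) again, and letting $r\to0$, we get
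\[
\iint d(x,y)^{-a-2}\,d\lambda'(y)\,d\mu(x)<\infty.
\]
In particular, $\lambda'\le\mu$ is nonzero and has finite $(a+2)$-energy.

After finitely many steps we obtain a nonzero measure on $S$ with finite $a$-energy for some $a\ge n-3$. By \cite[Theorem 8.7]{Mat}, $S$ has Hausdorff dimension at least $n-3$. This contradicts Proposition \ref{prop:facts}(iii).
\end{proof}

\subsection{Failure of the estimates with better exponents or weaker assumptions}

We end by showing that the exponent $2$ and the assumptions of our theorems cannot be improved in general.

First, let $E$ be a minimizer whose boundary meets the interior of $K$, and let $y$ be a regular point there. Let $\phi\ge0$ be a smooth function on $\partial^*E$, equal to $1$ near $y$ and with small support. Let $F_t$ be obtained by adding to $E$ the region below the normal graph of $t\phi$. Since $\partial^*E$ is minimal, for small $t>0$ we have
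\[
\delta(F_t)\le Ct^2,\qquad|F_t\setminus E|\ge ct,\qquad\int_{F_t\setminus E}\frac{dx}{|x-y|^{n-1}}\ge c\,t\log\frac1t.
\]
Thus the exponent $2$ cannot be lowered, and \eqref{eq:strong} fails for $\alpha=n-1$. The range of $\alpha$ in Theorem \ref{thm:strong} is therefore optimal for $n\le3$. We do not know the optimal range in higher dimensions.

Second, it is not enough that $E$ be minimizing among the competitors with $F\Delta E\subset K$. In the plane, let $K=[-1,1]^2$ and $E=\{|x_1|>|x_2|\}\setminus K$. The shortest ways of joining the four corners of $K$ in pairs are the two pairs of opposite sides. Hence $E$ and $E\cup K$ are both minimizing in this class, and $\delta(E\cup K)=0$.

Finally, the second term on the right-hand side of \eqref{eq:riem} cannot be dropped when $K$ contains a component of $\partial^*E$, even if $E$ is the unique minimizer. Let $(N,g_N)$ be a closed connected manifold of dimension $n-1$. Consider $\Omega=N\times(-1,1)$, viewed as a subset of a closed manifold, with the metric $dt^2+(1+t^4)^2g_N$. Let $E=\{t<0\}$. The unit field $\partial_t$ has divergence $4(n-1)t^3/(1+t^4)$, so the divergence theorem gives
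\[
\delta(F)\ge2(n-1)\int_{F\Delta E}|t|^3\qquad\text{whenever }F\Delta E\Subset\Omega.
\]
In particular, $E$ is the unique minimizer. On the other hand, for small $\tau>0$ the sets $F_\tau=\{t<\tau\}$ satisfy $\delta(F_\tau)\le C\tau^4$ and $|F_\tau\Delta E|\ge c\tau$.

\end{document}
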